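\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\br}{\mathbf r}
\newcommand{\bw}{\mathbf w}
\newcommand{\bN}{\mathbf N}
\newcommand{\be}{\mathbf e}
\newcommand{\sH}{\mathsf H}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\sD}{\mathsf D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbG}{\mathbb G}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\dt}{\partial_t}
\newcommand{\dtau}{\partial_\tau}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Abs}[1]{\Vert #1\Vert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\numberwithin{equation}{section}
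\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Modulation of water waves with vorticity]{Validity of Whitham's modulation equations for water waves of finite amplitude on currents with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify Whitham's modulation theory for gravity water waves whose amplitude stays fixed as the modulation parameter $\eps$ tends to zero. The flow is three dimensional, the bottom varies slowly, and the waves ride on a current whose speed and vertical shear are of order one. Given an analytic field of nondegenerate periodic waves, we construct smooth solutions of the free surface Euler equations that stay within $O(\eps)$ of the modulated wave train for a time of order $1/\eps$. Neither the spectral stability of the waves nor the hyperbolicity of the modulation equations is assumed. Nondegeneracy holds at small amplitude, and outside a discrete set along analytic branches of large waves. As applications, we obtain Whitham's system of 1967 and the Saint-Venant equations with radiation stress, and we prove that waves turn a vertical vorticity of size $\eps$ into a horizontal vorticity of size one.
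\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}

Consider a layer of ideal fluid over a slowly varying bottom. In units where gravity, density and the typical depth are equal to one, the fluid occupies the region $b(\eps x)<z<\zeta(t,x)$, where $x$ is a two dimensional horizontal variable. Its velocity $\bu$ and its pressure $P$ satisfy
\begin{equation}\label{euler}
\dt\bu+\bu\cdot\nabla_{x,z}\bu=-\nabla_{x,z}P-\be_z,\qquad \nabla_{x,z}\cdot\bu=0,
\end{equation}
together with
\begin{equation}\label{bc}
\dt\zeta=\bu\cdot\bN\ \mbox{ and }\ P=0\ \mbox{ at the surface},\qquad \bu\cdot\bN_b=0\ \mbox{ at the bottom},
\end{equation}
where $\bN=(-\nabla_x\zeta,1)$ and $\bN_b=(-\eps(\nabla b)(\eps x),1)$. The small number $\eps$ compares the depth with the horizontal scale of the bottom and of the currents. Its square is the usual shallowness parameter.

Castro and Lannes \cite{CL} proved, for a flat bottom, that solutions exist and are uniformly bounded for a time of order $1/\eps$ if they vary horizontally on the scale $1/\eps$ only and have vorticity $O(\eps)$. Topography was added in \cite{Mel}. The motivation of \cite{CL} was the exchange of energy between waves and currents, of which rip currents are an example. However, the waves that drive coastal currents have a wavelength comparable to the depth, and such flows are not covered by these estimates.

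The classical description of this situation goes back to the radiation stress of Longuet-Higgins and Stewart \cite{LHS} and to the modulation theory of Whitham \cite{Wh65,Wh67}. The flow is assumed to be close, near each point, to an exact periodic wave, and one writes evolution equations for the parameters of this wave: wave vector, wave action, mean depth and mean current. See \cite{Luke,BG,Hayes,AM,SP} for the development of this theory, and \cite{VY,OF} for recent coupled models of waves and currents. All these derivations are formal.

Modulation equations have been justified for some model problems: integrable equations \cite{LL}, nonlinear Schr\"odinger equations \cite{DS,BKS,BKZ}, and semilinear wave equations \cite{Leb}. For water waves, the rigorous results on wave trains concern irrotational flows whose amplitude tends to zero with $\eps$, and they lead to Schr\"odinger equations \cite{TW,Totz,DSW}. The long time results with vorticity \cite{GP} are also restricted to small solutions. We are not aware of any justification of Whitham's equations for water waves, even for two dimensional irrotational flows over a flat bottom. A serious obstacle is that Stokes waves are unstable \cite{BM,BMV,CNS}, with growth rates that do not depend on $\eps$, while the modulation takes place on the time scale $1/\eps$. The modulation equations themselves are often not hyperbolic \cite{Wh67}. Two questions are therefore addressed here:
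\begin{enumerate}
\item Do solutions of \eqref{euler}--\eqref{bc} follow the modulation equations for a time of order $1/\eps$ when the amplitude is kept fixed?
\item What are these equations when the current carries vorticity, and can the current be taken independent of depth, as in the classical theory?
\end{enumerate}

We answer the first question positively for analytic modulations, in three dimensions, with topography and vorticity. With $(\tau,X)=(\eps t,\eps x)$, the limit system reads
\begin{equation}\label{mod}
\left\lbrace
\begin{array}{l}
\dtau h+\nabla\cdot(hU)=0,\\[1pt]
\dtau m+(\curl m)\,U^\perp+\nabla B=0,\\[1pt]
\dtau k+\nabla\Omega=0,\\[1pt]
\dtau A+\nabla\cdot\cF=0.
\end{array}\right.
\end{equation}
The wave vector $k$ and the wave action $A$ are functions of $(\tau,X)$. The fluid is foliated by material surfaces labelled by $s\in[0,1]$, and the mean thickness $h$ and mean tangential velocity $m$ of these layers are functions of $(\tau,X,s)$. The Lagrangian mean velocity $U$, the Bernoulli function $B$, the frequency $\Omega$ and the flux $\cF$ are those of the exact periodic wave with parameters $(h,m,k,A)$. No expansion in the amplitude is made.

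For irrotational flows, \eqref{mod} is Whitham's system. The dependence on $s$ cannot be dropped in general: if the current is initially independent of depth but has vertical vorticity, then a vertical shear of order one develops. The creation of horizontal vorticity from vertical vorticity is one of the questions raised in \cite{CL}. It appears as a higher order effect in the long wave models of \cite{CL2}, and here it occurs at leading order.

The proof overcomes the instability by accuracy. We construct an approximate solution with error $e^{-c/\eps}$, and we show that errors grow at most like $e^{Ct}$, with $C$ independent of $\eps$. This general strategy was used by Lebeau \cite{Leb} for semilinear wave equations. The main difficulty for the Euler equations is that the periodic waves depend on arbitrary functions of depth, and that no derivative in the fast variables may be lost at any of the $c/\eps$ steps of the expansion. We use the Lagrangian mean coordinates of Andrews and McIntyre \cite{AM}, in which the vorticity equation is integrated exactly. The remaining problem for the oscillations turns out to be Fredholm of index zero in suitable anisotropic spaces, and the whole expansion is then given by a single fixed point argument.

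\medbreak

The paper is organized as follows. The Lagrangian mean formulation is derived in Section \ref{sect2}, which ends with the main result, Theorem \ref{main}. The problem satisfied by the periodic waves is studied in Section \ref{sect3}, where we check the assumptions of the theorem for small and for large waves. The approximate solution is built in Section \ref{sect4}. Section \ref{sect5} contains the stability estimate and the end of the proof. In Section \ref{sect6} we give the Hamiltonian structure of \eqref{mod} and the applications.

\subsection{Notations}

- $\T^2=\R^2/\Gamma$ is a fixed flat torus and $\T^2_\eps=\R^2/\eps^{-1}\Gamma$. We take $X\in\T^2$, $x\in\T^2_\eps$ and $1/\eps\in\N$.\\
- $\nabla$ is the gradient in $X$. For a horizontal field $m$ we write $m^\perp=(-m_2,m_1)$ and $\curl m=\partial_1m_2-\partial_2m_1$. Horizontal vectors are also seen as vectors of $\R^3$.\\
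- A \emph{profile} is a function $f$ of $(\theta,s)\in\T\times[0,1]$, with $\T=\R/2\pi\mathbb Z$. We write $f'=\partial_\theta f$ and $f_s=\partial_sf$. Its mean in $\theta$ is $\ov f$, and its oscillating part is $f-\ov f$.\\
- An integer $N\geq5$ is fixed, and $J=N+8$. For profiles, $H^l=H^l(\T\times(0,1))$ and $H^l_+=\{f\in H^l:\ f'\in H^l\}$. These spaces are algebras for $l\geq 2$, and $H^l\subset H^{l-1}_+$.\\
- Two flows are compared after straightening each fluid domain onto $\cS=\T^2_\eps\times(0,1)$, by means of
\begin{equation}\label{straight}
z=\Sigma(t,x,r):=b(\eps x)+r\big(\zeta(t,x)-b(\eps x)\big),\qquad 0<r<1 .
\end{equation}
- Initial data are \emph{compatible} if the velocity is divergence free and tangent to the bottom. The Rayleigh--Taylor coefficient $\mfa$ is the trace of $-\partial_zP$ at the surface.

\section{A Lagrangian mean formulation of the equations}\label{sect2}

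\subsection{The profile equations}

Let $\Theta(\tau,X)$ be a phase, and set $k=\nabla\Theta$ and $\Omega=-\dtau\Theta$. We parametrize the fluid by $(y,s)\in\T_\eps^2\times[0,1]$ through
$$
\bx=(y+\xi,\,Z),
$$
where $\xi\in\R^2$ and $Z\in\R$ are profiles depending on $(\tau,X)$. They are evaluated at
\begin{equation}\label{eval}
\tau=\eps t,\qquad X=\eps y,\qquad \theta=\eps^{-1}\Theta(\eps t,\eps y).
\end{equation}
Along a fluid particle, $s$ is constant and $y$ moves with a velocity $U(\tau,X,s)$ that does not depend on $\theta$. The derivatives in $y_1$, $y_2$, $s$ and the material derivative become
\begin{gather*}
\sd_j=k_j\partial_\theta+\eps\partial_{X_j}\quad(j=1,2),\qquad \sd_3=\partial_s,\\
\sD=-\sigma\partial_\theta+\eps(\dtau+U\cdot\nabla),\qquad\mbox{with}\quad \sigma=\Omega-k\cdot U .
\end{gather*}
The velocity and the columns of the Jacobian matrix of $\bx$ are
$$
u=(U+\sD\xi,\sD Z),\qquad F_j=(\be_j+\sd_j\xi,\sd_jZ)\quad(j=1,2),\qquad F_3=(\xi_s,Z_s).
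$$
We also set $\bx'=(\xi',Z')$, $K_1=F_2\times F_3$, $K_2=F_3\times F_1$ and $K_3=F_1\times F_2$.

Let $h$, $m=(m_1,m_2)$ and $B$ be independent of $\theta$, let $m_3=0$, and let $\phi$ be a scalar profile. We define
$$
p=B-m\cdot U+\tfrac12|u|^2-Z-\sD\phi .
$$
The \emph{profile equations} are
\begin{subequations}\label{prof}
\begin{align}
\det(F_1,F_2,F_3)&=h,\label{pa}\\
u\cdot F_j&=m_j+\sd_j\phi\qquad(j=1,2,3),\label{pb}\\
Z&=b(X+\eps\xi)\qquad\mbox{at }s=0,\label{pc}\\
p&=0\qquad\mbox{at }s=1,\label{pd}\\
B_s&=U\cdot m_s,\label{pe}\\
A&=-\int_0^1h\,\ov{u\cdot\bx'}\,ds,\label{pf}
\end{align}
\end{subequations}
with the normalizations $\ov\xi=0$ and $\ov\phi_{\vert s=0}=0$. The flux of wave action is
$$
\cF_j=-\int_0^1\big(hU_j\,\ov{u\cdot\bx'}+\ov{p\,K_j\cdot\bx'}\big)\,ds\qquad(j=1,2).
$$
The next lemma shows that \eqref{prof} and \eqref{mod} imply the Euler equations exactly. The identity \eqref{action} is the action law of Hayes \cite{Hayes}, see also \cite{AM}.

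\begin{lemma}\label{lemexact}
Assume that \eqref{pa}--\eqref{pc}, \eqref{pe}, \eqref{pf} and the first three equations of \eqref{mod} hold, and that $\curl k=0$. Then
\begin{equation}\label{eulerlag}
h(\sD u+\be_z)+\sum_{j=1}^3K_j\,\sd_jp=0,\qquad \sum_{j=1}^3K_j\cdot\sd_ju=0,
\end{equation}
and
\begin{equation}\label{action}
\eps\,(\dtau A+\nabla\cdot\cF)=\big(\ov{p\,K_3\cdot\bx'}\big)_{\vert s=1}.
\end{equation}
\end{lemma}

\begin{proof}
The equations on $k$ imply that $-\Omega\partial_\theta+\eps\dtau$, $\sd_1$, $\sd_2$, $\sd_3$ and $\partial_\theta$ commute. Hence
$$
[\sD,\sd_j]=-\sum_{i\leq2}(\sd_jU_i)\,\sd_i,\qquad \sD F_j=\sd_ju-\sum_{i\leq 2}(\sd_jU_i)F_i .
$$
Applying $\sD$ to \eqref{pb} gives
$$
\sD u\cdot F_j+\sd_j\big(\tfrac12|u|^2-\sD\phi\big)=\sD m_j+m\cdot\sd_jU=-\sd_j(B-m\cdot U).
$$
The last equality is the second equation of \eqref{mod} for $j=1,2$, and it is \eqref{pe} for $j=3$. Thus $(\sD u+\be_z)\cdot F_j+\sd_jp=0$. Multiplying by $K_j$ and summing over $j$, we get the first equation of \eqref{eulerlag}. Applying $\sD$ to \eqref{pa} gives $\sum K_j\cdot\sd_ju-\eps h\nabla\cdot U=\sD h$. The second equation of \eqref{eulerlag} then follows from the first one of \eqref{mod}.

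We now take the scalar product of the first equation of \eqref{eulerlag} with $\bx'$ and average in $\theta$. Since $\sD\bx'=u'$, the first term gives
$$
h\,\ov{\sD(u\cdot\bx')}=\eps\dtau\big(h\,\ov{u\cdot\bx'}\big)+\eps\nabla\cdot\big(hU\,\ov{u\cdot\bx'}\big).
$$
We have $\sum\sd_jK_j=0$ (Piola's identity) and $\sum K_j\cdot F_j'=h'=0$, so the pressure term gives $\sum\ov{\sd_j(p\,K_j\cdot\bx')}$. It remains to integrate in $s$. There is no contribution from $s=0$: by \eqref{pc}, the vectors $F_1$, $F_2$ and $\bx'$ are all orthogonal there to $(-\eps\nabla b(X+\eps\xi),1)$, so that $K_3\cdot\bx'=0$.
\end{proof}

\begin{remark}\label{remalg}
The proof only uses differentiations and products. It therefore applies to formal series and to the linearized equations. If the assumptions hold up to some errors, the conclusions hold up to linear combinations of these errors and of their first derivatives. When $\eps=0$, the equations \eqref{mod} are not needed, and $K_3\cdot\bx'=Z'$.
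\end{remark}

\subsection{Periodic waves}

We split the unknowns into
\begin{align*}
M&=(h,m,k,A)\in\mathbb M:=H^{J-1}(0,1)\times H^J(0,1)^2\times\R^2\times\R,\\
W&=(\xi,Z,\phi,U,B,\Omega)\in\mathbb W,
\end{align*}
where $\mathbb W$ is the subspace of $(H^J_+)^4\times H^J(0,1)^3\times\R$ defined by the two normalizations. The equations \eqref{prof} are measured in the following spaces:
\begin{itemize}
\item \eqref{pa}, and \eqref{pb} for $j=3$, in $H^{J-1}_+$;
\item \eqref{pb} for $j=1,2$ in $H^J$;
\item \eqref{pc} in $H^{J+1/2}(\T)$ and \eqref{pd} in $H^{J-1/2}(\T)$;
\item \eqref{pe} in $H^{J-1}(0,1)$ and \eqref{pf} in $\R$.
\end{itemize}
With this choice, and apart from the term $b(X+\eps\xi)$, the equations and the flux $\cF$ are continuous polynomials in $(M,W,\eps\dtau W,\eps\nabla W)$.

When $\eps=0$, no derivative in $(\tau,X)$ is left in \eqref{prof}, and $b$ is just a number. A solution $(M,W)$ is then called a \emph{wave}. We shall see in \S\ref{sectplanar} that waves are the usual periodic travelling waves with vorticity, together with an arbitrary transverse current. The mean of \eqref{pb} shows that they satisfy
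\begin{equation}\label{drift}
U=m+\sa\,k,\qquad A=\int_0^1h\,\sa\,ds,\qquad\mbox{with}\quad \sa=\sigma\,\ov{|\bx'|^2},
\end{equation}
so that $\sa k$ is the drift induced by the wave. The mean depth is $\sH=\int_0^1h\,ds$.

\begin{defi}\label{defadm}
A wave is \emph{admissible} if it is smooth in $(\theta,s)$ and if
\begin{itemize}
\item[(A1)] $k\neq0$, $h>0$, $\sigma>0$ and $1+k\cdot\xi'>0$;
\item[(A2)] $p_s<0$ at $s=1$;
\item[(A3)] $Z'_{\vert s=1}\not\equiv0$, and the linearization of \eqref{prof} with respect to $W$, at fixed $M$ and $b$, has its kernel spanned by the translation mode $W'=(\xi',Z',\phi',0,0,0)$.
\end{itemize}
\end{defi}

Condition (A1) says that the wave travels faster than the fluid, and (A2) is the Rayleigh--Taylor condition. Condition (A3) ensures that the nearby waves are parametrized by $M$, which is needed to write the modulation equations in the form \eqref{mod}. It involves perturbations with the period of the wave only, and it is not a stability assumption.

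The Eulerian fields of a wave are the functions $\zeta_{\rm w}(\vartheta)$, $\bu_{\rm w}(\vartheta,z)$ and $P_{\rm w}(\vartheta,z)$, $2\pi$-periodic in $\vartheta$, defined by
$$
\zeta_{\rm w}(\theta+k\cdot\xi)=Z\quad\mbox{at }s=1,\qquad (\bu_{\rm w},P_{\rm w})(\theta+k\cdot\xi,Z)=(u,p).
$$

\subsection{Statement of the main result}

\begin{thm}\label{main}
Let $b:\T^2\to\R$ and $(M^0,W^0):\T^2\to\mathbb M\times\mathbb W$ be real analytic. Assume that $(M^0,W^0)(X)$ is, for all $X$, an admissible wave over the bottom $b(X)$, and that $k^0=\nabla\Theta^0$ for some $\Theta^0:\T^2\to\T$. Then there exist $\tau_*,c,C,\eps_0>0$ such that the following holds.

\noindent{\bf i.} The equations \eqref{mod}, coupled to \eqref{prof} with $\eps=0$, have a unique real analytic solution $(M,W)$ on $[0,\tau_*]\times\T^2$ with initial value $(M^0,W^0)$ and such that $\ov{Z\,\partial_\theta Z^0}=0$ at $s=1$.

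\noindent{\bf ii.} Let $(\zeta_{\rm w},\bu_{\rm w},P_{\rm w})(\tau,X,\cdot)$ be the Eulerian fields of this solution, and let $\Theta=\Theta^0-\int_0^\tau\Omega$. There is a real analytic function $\Theta_1$ and, for all $\eps\leq\eps_0$ with $1/\eps\in\N$, a smooth solution $(\zeta,\bu,P)$ of \eqref{euler}--\eqref{bc} on $[0,\tau_*/\eps]$ such that
\begin{equation}\label{mainest}
\sup_{0\leq t\leq\tau_*/\eps}\big\Vert(\zeta,\bu,P)-(\zeta_{\rm w},\bu_{\rm w},P_{\rm w})(\eps t,\eps x,\vartheta^\eps)\big\Vert_{W^{N-2,\infty}(\cS)}\leq C\eps,
\end{equation}
where $\vartheta^\eps=(\eps^{-1}\Theta+\Theta_1)(\eps t,\eps x)$.

\noindent{\bf iii.} All smooth compatible initial data at a distance at most $e^{-c/\eps}$ from those of {\bf ii}, in $H^N(\T_\eps^2)\times H^N(\cS)$, also generate a smooth solution on $[0,\tau_*/\eps]$ that satisfies \eqref{mainest}.
\end{thm}

The proof is completed in \S\ref{sectproof}. Data satisfying the assumptions are provided in \S\ref{sectexist}.

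\begin{remark}
No smallness is required of the amplitude, of the current, of its shear, or of the variations of the bottom. The data must be analytic in the slow horizontal variable, but not in the vertical one.

The theorem has limitations. The initial data are prepared to exponential accuracy, and $\tau_*$, although independent of $\eps$, may be smaller than the lifespan of the solution of \eqref{mod}. In view of the instabilities recalled in the introduction, we do not expect that these restrictions can be removed in general. Critical layers and breaking waves are not covered.
\end{remark}

\section{The profile problem}\label{sect3}

Throughout this section, $\eps=0$.

\subsection{Reduction to a planar flow}\label{sectplanar}

After a rotation we may assume that $k=\kappa\be_1$ with $\kappa>0$. For $j=2$, equation \eqref{pb} reads $U_2-\sigma\xi_2'=m_2$. If $\sigma>0$, it gives $U_2=m_2$ and $\xi_2=0$. Let
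$$
c=\Omega/\kappa,\qquad \br=(\theta/\kappa+\xi_1,Z),\qquad v=-\sigma\br',\qquad\varphi=\phi-c\,\xi_1 .
$$
Then $(u_1,u_3)=c\,\be_1+v$. Using \eqref{pb} for $j=1$, one finds that $p+\frac12|v|^2+Z$ is independent of $\theta$. Equation \eqref{pe} and the mean of \eqref{pd} determine $B$, and the rest of \eqref{pa}--\eqref{pd} becomes
\begin{equation}\label{planar}
\left\lbrace
\begin{array}{l}
\kappa\,\br'\wedge\br_s=h,\\[2pt]
v\cdot d\br=\kappa^{-1}(m_1-c)\,d\theta+d\varphi,\\[2pt]
Z_{\vert s=0}=b,\qquad \big(\tfrac12|v|^2+Z\big)'_{\vert s=1}=0 .
\end{array}\right.
\end{equation}
Under (A1), $\br$ parametrizes a periodic domain of the $(x_1,z)$ plane. In this domain, $v=(-\partial_z\Psi,\partial_{x_1}\Psi)$, where the stream function $\Psi$ and the vorticity $\omega=\Delta\Psi$ depend only on $s$:
$$
\Psi_s=\sigma h/\kappa,\qquad \omega=-\partial_sm_1/h=:\gamma(\Psi).
$$
Thus $v$ is a steady water wave with vorticity in the sense of \cite{CS}, with $v_1<0$.

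Conversely, any such steady wave gives a solution of \eqref{planar}. One labels the streamlines by $s$ and parametrizes each of them by a multiple of the travel time, the origin of $\theta$ being fixed by $\ov{\xi_1}=0$.

\begin{remark}\label{remreg}
A wave in $\mathbb M\times\mathbb W$ that satisfies (A1) is smooth if $h$ and $m$ are. Indeed, if $\sigma\in C^{l,1/2}$, then $\gamma\in C^{l+1,1/2}$. The height $\mathsf z(x_1,\Psi)$ of the streamlines solves a quasilinear elliptic equation with an oblique boundary condition \cite{CS}, so it is of class $C^{l+3,1/2}$. The travel time $2\pi/\sigma=\int\partial_\Psi\mathsf z\,dx_1$ is then of class $C^{l+2,1/2}$, and one can iterate.
\end{remark}

\subsection{The linearized problem}

\begin{lemma}\label{lemfred}
Consider a smooth wave satisfying {\rm(A1)}. Let $\cL$ be the linearization of \eqref{pa}--\eqref{pe} with respect to $(\xi,Z,\phi,U,B)$. Then $\cL$ is a Fredholm operator of index zero.
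\end{lemma}

\begin{proof}
Variations are denoted by a dot. Equation \eqref{pb} for $j=2$ determines $\dot U_2$ and $\dot\xi_2$, while \eqref{pe} and the mean of \eqref{pd} determine $\dot B$. We are left with the linearization of \eqref{planar}, in which we take $\dot\sigma$ as unknown instead of $\dot U_1$.

Write $\dot\br=\eta^\theta\br'+\eta^s\br_s$, and let $\bw=\dot v-\dot\br\cdot\nabla_{x_1,z}v$ be the Eulerian variation of the velocity. Then $\bw=w^\theta\br'+w^s\br_s$, with
\begin{equation}\label{weta}
w^\theta=-\sigma(\eta^\theta)'+\sigma_s\eta^s-\dot\sigma,\qquad w^s=-\sigma(\eta^s)'.
\end{equation}
The map $(\dot\br,\dot\sigma)\mapsto(\bw,\ov{\eta^s})$ is an isomorphism onto $\{\bw\in (H^J)^2:\ov{w^s}=0\}\times H^J(0,1)$. Indeed, \eqref{weta} gives in turn $\eta^s$, $\dot\sigma$ and the oscillating part of $\eta^\theta$, and the mean of $\eta^\theta$ is fixed by the normalization of $\dot\xi_1$. We now express each equation in these unknowns.

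\noindent- \emph{The Jacobian.} Its variation is $f=(h\eta^\theta)'+(h\eta^s)_s$. Prescribing $f$ in $H^{J-1}_+$ amounts to prescribing
$$
\ov f=(h\,\ov{\eta^s})_s\in H^{J-1}(0,1)\qquad\mbox{and}\qquad \dive\bw=-\sigma f'/h,
$$
the latter being an arbitrary element of $H^{J-1}$ with zero mean in $\theta$.

\noindent- \emph{The velocity form.} A form $g_1d\theta+g_2ds$ with $(g_1,g_2)\in H^J\times H^{J-1}_+$ is the differential of an element of $H^J_+$ if and only if $g_2'-\partial_sg_1$ and $\ov{g_1}_{\vert s=0}$ vanish. These two quantities range over all of $H^{J-1}\times\R$. We may therefore eliminate $\dot\varphi$ and prescribe them instead. The variation of $v\cdot d\br$ is the sum of $\bw\cdot d\br$ and of the Lie derivative of $v\cdot d\br$ along $\dot\br$. Since $f$ is already given, we are prescribing
\begin{equation}\label{lincurl}
\curl\bw+\omega_s\eta^s\qquad\mbox{and}\qquad\big(\ov{\bw\cdot\br'}+\kappa^{-1}\partial_sm_1\,\ov{\eta^s}\big)_{\vert s=0}.
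\end{equation}

\noindent- \emph{The bottom.} There $\dot Z=Z_s\eta^s$, with $Z_s>0$. Prescribing it in $H^{J+1/2}(\T)$ amounts to prescribing $\ov{\eta^s}$ and $w^s$ at $s=0$, the latter in $H^{J-1/2}(\T)$ and with zero mean.

\noindent- \emph{The surface.} We prescribe in $H^{J-1/2}(\T)$ the oscillating part of
\begin{equation}\label{lintop}
-\sigma\,\bw\cdot\br'+\eta^s\,\partial_s\big(\tfrac12|v|^2+Z\big).
\end{equation}

The terms containing $\eta^s$ in \eqref{lincurl} and \eqref{lintop} are compact, because $\eta^s\in H^J_+$ has traces in $H^{J+1/2}(\T)$. Let us drop them. Then $\ov{\eta^s}$ is found by an integration in $s$. The field $\bw$ has prescribed divergence and curl, prescribed normal component at the bottom, and prescribed tangential component at the surface (the mean of which is given by Stokes' formula).

This div-curl problem has a unique solution in $H^J$. Indeed, once the divergence and the curl are removed by solving two Dirichlet problems, the field is the sum of a multiple of $\be_1$ and of the gradient of a periodic harmonic function, with Dirichlet data at the surface and Neumann data at the bottom. The constraint $\ov{w^s}=0$ follows from the divergence theorem. Hence $\cL$ is a compact perturbation of an isomorphism.
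\end{proof}

To remove the translation mode, we introduce a function $e(\theta)$ and an additional real unknown $\lambda$, and we replace \eqref{pd} by
\begin{equation}\label{border}
p=\lambda e\qquad\mbox{and}\qquad \ov{Ze}=0\qquad\mbox{at }s=1 .
\end{equation}
We call the resulting system the \emph{bordered} profile equations.

\begin{proposition}\label{propiso}
Consider an admissible wave, and take $e=Z'_{\vert s=1}$. Then the linearization $L$ of the bordered profile equations with respect to $(W,\lambda)$, at this wave and at $\lambda=0$, is an isomorphism.
\end{proposition}

\begin{proof}
Compared with $\cL$, there are two more scalar unknowns and two more scalar equations, so $L$ has index zero. Let $(\dot W,\dot\lambda)$ be in its kernel. By Remark \ref{remalg}, we have $\ov{\dot p\,Z'}=0$ at $s=1$, that is, $\dot\lambda\,\ov{e^2}=0$. Therefore $\dot\lambda=0$, and $\dot W$ is a multiple of $W'$ by (A3). The second condition in \eqref{border} then gives $\dot W=0$.
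\end{proof}

By the analytic implicit function theorem, the bordered equations can be solved for $(W,\lambda)$ in terms of $(M,b)$ near any admissible wave, and $\lambda=0$ by \eqref{action}. In particular, Theorem \ref{main} applies to all analytic $(M^0,b)$ that are smooth in $s$ and close enough to the parameters of one admissible wave, provided that $k^0$ derives from a phase.

\subsection{Existence of admissible waves}\label{sectexist}

We start with small amplitudes, for which the other parameters may have large variations. For $\sigma=\Omega-k\cdot m>0$ and $\ell\geq1$, let
$$
\Lambda_\ell=\min\Big\{\int_0^1\sigma^2\big(h^{-1}f_s^2+\ell^2|k|^2hf^2\big)ds:\ f(0)=0,\ f(1)=1\Big\}.
$$
The dispersion relation of linear waves on the current $m$ is $\Lambda_1=|k|^2$. If $m$ does not depend on $s$, it reads $\sigma^2=|k|\tanh(|k|\sH)$ and always has a positive solution.

\begin{proposition}\label{propsmall}
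Let $b$ and $(h,m,k)$ be real analytic in $X\in\T^2$ and smooth in $s$, with $h>0$ and $k\neq0$. Assume that for all $X$ the equation $\Lambda_1=|k|^2$ has a solution $\Omega>\max_sk\cdot m$. Then there is $A_*>0$ such that, for every real analytic $A$ with $0<A\leq A_*$, there is a real analytic $W$ for which $(M,W)(X)$ is an admissible wave for all $X$.
\end{proposition}

\begin{proof}
For every $\Omega$, the equations \eqref{pa}--\eqref{pe} have the flat solution
$$
\xi=0,\quad\phi=0,\quad Z=b+\int_0^sh,\quad U=m,\quad B=b+\sH+\tfrac12|m|^2 .
$$
The corresponding operator $\cL_\Omega$ preserves the Fourier modes in $\theta$, and it is injective on the mode zero. On the mode $\ell\neq0$, we write $\dot Z=f(s)e^{i\ell\theta}$ and eliminate $\dot\xi$ and $\dot\phi$. This gives the Sturm--Liouville problem (compare \cite{CS})
\begin{equation}\label{SL}
(\sigma^2h^{-1}f_s)_s=\ell^2|k|^2\sigma^2hf,\qquad f(0)=0,\qquad(\sigma^2h^{-1}f_s-|k|^2f)(1)=0 .
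\end{equation}
It has a nonzero solution if and only if $\Lambda_{|\ell|}=|k|^2$. Now $\Lambda_\ell$ is strictly increasing in $\ell$, and $\partial_\Omega\Lambda_1>0$. Hence the frequency $\Omega$ of the statement is unique and analytic in $X$, and the kernel of $\cL_\Omega$ is two dimensional and carried by the modes $\ell=\pm1$.

If $W_1\neq0$ belongs to this kernel, then $(\partial_\Omega\cL_\Omega)W_1$ is not in the range of $\cL_\Omega$. Otherwise, the same elimination would give a solution of \eqref{SL} differentiated with respect to $\Omega$. Testing against the conjugate of $f$, we would get $\int\sigma(h^{-1}|f_s|^2+|k|^2h|f|^2)=0$. By Lemma \ref{lemfred}, $\partial_\Omega\cL_\Omega$ therefore maps the kernel onto a complement of the range.

We apply the analytic form of the Crandall--Rabinowitz theorem \cite{CR,BT} in the subspace where $Z$ is even and $\xi,\phi$ are odd. It gives waves $W(a)$, analytic in $(a,X)$, where $a$ is the coefficient of $\cos\theta$ in $Z_{\vert s=1}$. For small $a$ they satisfy (A1) and (A2), and they are smooth by Remark \ref{remreg}. By \eqref{drift}, their action is $A(a)=A_2a^2+O(a^3)$ with $A_2>0$. Thus $a>0$ is an analytic function of $X$ and of the small number $A>0$.

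It remains to check (A3). Linearize \eqref{pa}--\eqref{pe} at $W(a)$ with respect to all the components of $W$, and set $\dot\Omega=\dot\nu/a$. As $a\to0$, the resulting operator converges in norm to
$$
(\dot W,\dot\nu)\mapsto\cL_\Omega\dot W+\dot\nu\,(\partial_\Omega\cL_\Omega)W_1,
$$
where $W_1\neq0$ is in the kernel of $\cL_\Omega$. This limit is Fredholm and has a two dimensional kernel. For small $a\neq0$, the kernel has therefore dimension at most two, and it is spanned by $W(a)'$ and $\partial_aW(a)$. Since $\partial_aA\neq0$, only the multiples of $W(a)'$ satisfy the linearization of \eqref{pf}. All the smallness conditions are uniform in $X$, by compactness.
\end{proof}

We turn to large waves. We describe a planar wave, as in \cite{CS}, by the height $\mathsf z(x_1,\Psi)$ of its streamlines, which is a function on a fixed rectangle. An \emph{analytic branch} is a curve of nonflat waves satisfying (A1), with fixed period, flux and smooth vorticity function $\gamma$, along which $\mathsf z\in C^{3,1/2}$ has a real analytic parametrization near each point. Such curves are the outcome of analytic global bifurcation theory, which continues small waves up to the onset of stagnation; see \cite{BT} and \cite[Chapter 3]{Con}.

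\begin{proposition}\label{proplarge}
If one wave of an analytic branch satisfies {\rm(A3)}, then all of them do, except for a discrete set of values of the parameter. This is the case if the branch bifurcates from a flat solution with $\Lambda_1=|k|^2$. For irrotational waves, {\rm(A2)} always holds.
\end{proposition}

\begin{proof}
We describe the kernel in (A3) with the notations of the proof of Lemma \ref{lemfred}, now allowing $\dot c\neq0$. For an element of the kernel, $\ov{\eta^s}=0$ and $\bw=(-\partial_z\varrho,\partial_{x_1}\varrho)$, with $\varrho$ periodic and zero at the bottom. By \eqref{weta}, we have $\Psi_s\eta^s=-(\varrho-\ov\varrho)$.

The circulation at the bottom gives $\dot c=\langle\partial_z\varrho\rangle_b$, where $\langle\cdot\rangle_b$ is the mean over the bottom. By \eqref{drift}, the linearization of \eqref{pf} is $\int_0^1h\dot U_1\,ds=0$, where $\dot U_1=\dot c+\ov{w^\theta}/\kappa$. Moreover $hw^\theta/\kappa=-\varrho_s$. Hence the kernel is isomorphic to the space of periodic solutions of
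\begin{equation}\label{scalar}
\left\lbrace
\begin{array}{l}
\Delta\varrho=\gamma'(\Psi)(\varrho-\ov\varrho),\qquad \varrho_{\vert s=0}=0,\qquad \ov\varrho_{\vert s=1}=\sH\langle\partial_z\varrho\rangle_b,\\[4pt]
\displaystyle\nabla\Psi\cdot\nabla\varrho-\frac{\partial_z\big(\frac12|\nabla\Psi|^2+z\big)}{\partial_z\Psi}\,(\varrho-\ov\varrho)\quad\mbox{is constant at }s=1,
\end{array}\right.
\end{equation}
where $\nabla$ and $\Delta$ act in $(x_1,z)$ and $\gamma'$ is the derivative of $\gamma$. The translation mode corresponds to $\partial_{x_1}\Psi$.

In the variables $(x_1,\Psi)$, the coefficients of \eqref{scalar} are rational functions of the derivatives of $\mathsf z$ of order at most two, apart from the fixed function $\gamma'$. Also $\ov\varrho=\int\varrho\,\partial_\Psi\mathsf z\,dx_1/\int\partial_\Psi\mathsf z\,dx_1$. By Schauder theory, \eqref{scalar} is thus the kernel of an analytic family of Fredholm operators on a fixed subspace of $C^{2,1/2}$. By a Lyapunov--Schmidt reduction to an analytic matrix, the set where this kernel has dimension at least two is, near each point, either discrete or everything. The first claim follows by connectedness.

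Near the bifurcation point, the waves of the branch are among those constructed in the proof of Proposition \ref{propsmall}, by the uniqueness part of the Crandall--Rabinowitz theorem. This gives the second claim. Finally, the pressure of an irrotational wave is superharmonic, with $\partial_zP_{\rm w}=-1$ at the bottom, so (A2) follows from Hopf's lemma.
\end{proof}

\section{Construction of an approximate solution}\label{sect4}

From now on, the assumptions of Theorem \ref{main} are in force.

\subsection{An algebra of formal series}

The following norms combine those of Boutet de Monvel and Kr\'ee \cite{BK} for analytic symbols with the Banach algebra approach to the Cauchy--Kovalevskaya theorem \cite{Wag}. Let $0<\rho,\delta<1$, and let $E$ be a Banach space. We denote by $\bbG(E)$ the Banach space of formal series
$$
f=\sum_{n,i\geq0}\eps^n\frac{\tau^i}{i!}f_{n,i}(X),\qquad f_{n,i}\in C^\infty(\T^2;E),
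$$
such that
$$
\Abs{f}_\bbG=\sum_{n,i,\alpha}\frac{\delta^{2n+i}\rho^{\,n+i+|\alpha|}}{(n+i+|\alpha|)!}\,\sup_X|\partial_X^\alpha f_{n,i}|_E<\infty .
$$

\begin{lemma}\label{lemalg}
Let a bilinear product $E_1\times E_2\to E_3$ of norm at most one be given. Then, for $l=1,2$,
\begin{gather*}
\Abs{gf}_\bbG\leq\Abs{g}_\bbG\Abs{f}_\bbG,\qquad \Big\Vert\int_0^\tau g\,\partial_{X_l}f\Big\Vert_\bbG\leq\delta\Abs{g}_\bbG\Abs{f}_\bbG,\\
\Abs{\eps\dtau f}_\bbG\leq\delta\Abs{f}_\bbG,\qquad\Abs{\eps\partial_{X_l}f}_\bbG\leq\delta^2\Abs{f}_\bbG .
\end{gather*}
A real analytic function of $X$ belongs to $\bbG(E)$ if $\rho$ is small enough, and its norm does not depend on $\delta$.
\end{lemma}

\begin{proof}
Call $d=n+i+|\alpha|$ the degree of $(n,i,\alpha)$. In the Leibniz formula for $\partial^\alpha(gf)_{n,i}$, consider the term in which $g$ carries the index $(n_1,i_1,\alpha_1)$, of degree $d_1$. Its coefficient is $\binom{i}{i_1}\binom{\alpha}{\alpha_1}$, which is at most $\binom{d}{d_1}$ by Vandermonde's identity. This proves the first inequality.

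For the second one, the integration raises the degree of the result to $d+1$ and brings a factor $\delta$, while the index carried by $f$ has degree $d-d_1+1$. We conclude since $\binom{d}{d_1}\leq\binom{d+1}{d_1}$. The operators $\eps\dtau$ and $\eps\partial_{X_l}$ shift the indices without changing the degree, which gives the other two inequalities. The last statement follows from Cauchy's estimates.
\end{proof}

\subsection{The formal solution}

\begin{proposition}\label{propformal}
There is a formal solution $(M,W)=\sum_n\eps^n(M_n,W_n)$ of \eqref{mod} and \eqref{prof} with the following properties.
\begin{enumerate}
\item At $\tau=0$, one has $M=M^0$ and $W_0=W^0$. Moreover $\ov{Z\,\partial_\theta Z^0}=0$ at $s=1$.
\item There are $\tau_0,C_0>0$ and a complex neighborhood $\mathcal O$ of $[0,\tau_0]\times\T^2$ on which all the $(M_n,W_n)$ are holomorphic, with
\begin{equation}\label{gevrey}
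|(M_n,W_n)|_{\mathbb M\times\mathbb W}\leq C_0^{n+1}n! .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We first solve \eqref{mod} together with the bordered profile equations, where $e=\partial_\theta Z^0_{\vert s=1}$ depends on $X$. We write $V=(W,\lambda)$ and $V^0=(W^0,0)$.

\noindent{\bf Step 1.} The fixed point problem. The bordered equations have the form
$$
\cP(M,V)+\cR(M,V)=0 .
$$
Here $\cP$ is the system obtained for $\eps=0$. It is a polynomial whose coefficients are analytic in $X$, and $\cP(M^0,V^0)=0$. By Proposition \ref{propiso}, the operator $L=\partial_V\cP(M^0,V^0)$ is invertible for all $X$, so that $L^{-1}$ is analytic in $X$. We fix $\rho$ such that $M^0$, $V^0$, $b$, $e$ and $L^{-1}$ belong to the corresponding spaces $\bbG$. The constants below do not depend on $\delta$.

The term $\cR$ consists of monomials containing at least one factor $\eps\dtau W$ or $\eps\nabla W$, and of
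$$
b(X)-b(X+\eps\xi)=-\sum_{\alpha\neq0}\frac{(\eps\partial_X)^\alpha b}{\alpha!}\,\xi_{\vert s=0}^\alpha .
$$
By Lemma \ref{lemalg}, both the norm and the Lipschitz constant of $\cR$ are $O(\delta)$ on the unit ball of $\bbG$ centered at $(M^0,V^0)$.

The equations \eqref{mod} with initial value $M^0$ can be written $M=\mathcal I(M,V)$, where
$$
\mathcal I=M^0-\int_0^\tau\big(\nabla\cdot(hU),\ (\curl m)U^\perp+\nabla B,\ \nabla\Omega,\ \nabla\cdot\cF\big).
$$
The integrand takes its values in $\mathbb M$, since $U,B\in H^J(0,1)$. By Lemma \ref{lemalg} again, the norm and the Lipschitz constant of $\mathcal I-M^0$ are $O(\delta)$ on the same ball.

Consider the map
$$
(M,V)\mapsto\Big(\mathcal I(M,V),\ V-L^{-1}\big[\cP(\mathcal I(M,V),V)+\cR(M,V)\big]\Big).
$$
The expression $\cP(M^0,V)-L(V-V^0)$ is at least quadratic in $V-V^0$. Hence this map sends the ball of radius $\delta^{1/2}$ centered at $(M^0,V^0)$ into a ball of radius $O(\delta)$, with Lipschitz constant $O(\delta^{1/2})$. We fix $\delta$ small enough for it to be a contraction. The fixed point solves \eqref{mod} and the bordered equations. Its coefficient of order zero in $(\eps,\tau)$ is $(M^0,V^0)$, because this subset of the ball is closed and invariant.

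\noindent{\bf Step 2.} The multiplier vanishes. We have $\curl k=0$, since this holds at $\tau=0$ and $\dtau k=-\nabla\Omega$. So Lemma \ref{lemexact} applies. By the last equation of \eqref{mod}, the identity \eqref{action} becomes
$$
\lambda\,\big(\ov{e\,K_3\cdot\bx'}\big)_{\vert s=1}=0 .
$$
The second factor is a formal series whose coefficient of order zero is $\ov{e^2}>0$. It is therefore invertible, and $\lambda=0$.

\noindent{\bf Step 3.} Estimates. We have $(n+i+|\alpha|)!\leq4^{n+i+|\alpha|}\,n!\,i!\,\alpha!$. Any $f\in\bbG(E)$ thus satisfies
$$
|\partial^\alpha f_{n,i}|_E\leq\Abs{f}_\bbG\,\big(4\rho^{-1}\delta^{-2}\big)^{n+i+|\alpha|}\,n!\,i!\,\alpha! .
$$
Summing the Taylor series in $(\tau,X)$ gives \eqref{gevrey}.
\end{proof}

\subsection{Truncation}

We reduce $\tau_0$ so that $(M_0,W_0)$ satisfies (A1) and (A2) on $[0,\tau_0]\times\T^2$. We denote by $(\zeta_{\rm w},\bu_{\rm w},P_{\rm w})$ its Eulerian fields, and we set
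$$
\Theta=\Theta^0-\int_0^\tau\Omega_0,\qquad \Theta_1=-\int_0^\tau\Omega_1 .
$$

\begin{proposition}\label{propapp}
There are $c_0,K>0$ and, for $\eps$ small enough, functions $(\zeta_a,\bu_a,P_a)$ defined for $0\leq t\leq\tau_0/\eps$, such that:
\begin{enumerate}
\item their derivatives of order at most $N+3$ in $(t,x,z)$ are bounded by $K$, and the depth and the Rayleigh--Taylor coefficient are at least $1/K$;
\item they satisfy \eqref{bc}, and they satisfy \eqref{euler} up to errors whose derivatives of order at most $N+2$ in $(t,x,z)$ have an $L^2$ norm at most $e^{-c_0/\eps}$ at each time;
\item they satisfy \eqref{mainest}, with $\tau_*$ replaced by $\tau_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n_\eps$ be the integer part of $1/(6C_0\eps)$. For complex $\beta$ with $|\beta|\leq3\eps$, let
$$
(M^\beta,W^\beta)=\sum_{n\leq n_\eps}\beta^n(M_n,W_n).
$$
By \eqref{gevrey} and $n!\leq n_\eps^n$, these sums are bounded on $\mathcal O$, uniformly in $\eps$. Their derivatives in $(\tau,X)$ are then bounded on a smaller neighborhood.

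Insert them in \eqref{mod} and \eqref{prof}, with $\beta$ in place of $\eps$. The errors are holomorphic and uniformly bounded for $|\beta|\leq 3\eps$, and they vanish at order $n_\eps+1$ at $\beta=0$. By Schwarz's lemma, they are $O(3^{-n_\eps})$ at $\beta=\eps$. The same holds for each of their derivatives in $(\tau,X)$.

The equations on $k$ are linear, so they hold exactly, and $(k^\eps,\Omega^\eps)$ derives from the phase $\Theta^\eps=\Theta^0-\int_0^\tau\Omega^\eps$. Using $n!\leq2n^{n-2}$ for $n\geq2$, we also get from \eqref{gevrey}
\begin{equation}\label{firstorder}
(M^\eps,W^\eps)=(M_0,W_0)+O(\eps),\qquad \eps^{-1}\Theta^\eps=\eps^{-1}\Theta+\Theta_1+O(\eps).
\end{equation}

We subtract from $Z^\eps$ the error in \eqref{pc} multiplied by $1-s$, so that \eqref{pc} holds exactly. The errors in the other equations remain $O(3^{-n_\eps})$ in $C^{J-3}$. We then evaluate the profiles as in \eqref{eval}, with the phase $\Theta^\eps$. Since $1/\eps\in\N$, we obtain functions on $\T_\eps^2\times[0,1]$. The derivatives of $\xi$, $Z$, $u$ and $p$ of order at most $J-2$ in $(t,y,s)$ are uniformly bounded.

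For fixed $(t,s)$, the map $y\mapsto y+\xi$ has Jacobian $1+k\cdot\xi'+O(\eps)>0$ and is homotopic to the identity. It is therefore a diffeomorphism of $\T^2_\eps$. Since the Jacobian of $\bx$ is close to $h>0$, the vertical coordinate is increasing in $s$ at fixed $x=y+\xi$. Hence $\bx$ is a diffeomorphism onto a domain $b(\eps x)\leq z\leq\zeta_a(t,x)$, and the derivatives of its inverse are uniformly bounded.

We define $\bu_a\circ\bx=u$ and $P_a\circ\bx=p$, and we subtract from $P_a$ its trace at the surface, which is exponentially small. The kinematic conditions hold because $s=0$ and $s=1$ are material surfaces. By Lemma \ref{lemexact} and Remark \ref{remalg}, the equations \eqref{euler} hold up to $O(3^{-n_\eps})$ in $C^{J-4}$. Passing to $L^2$ norms only costs a factor $O(1/\eps)$. The lower bound on the Rayleigh--Taylor coefficient comes from (A2). This proves (1) and (2).

Finally, at the point $x=y+\xi$, we have $\vartheta^\eps=\theta+k\cdot\xi+O(\eps)$ by \eqref{firstorder} and Taylor's formula. The same is true for the derivatives. Together with the first part of \eqref{firstorder}, this gives (3).
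\end{proof}

\section{Stability of approximate solutions}\label{sect5}

\subsection{The energy estimate}

We use the classical local theory of \eqref{euler}--\eqref{bc} in the following form. \emph{Let $\eps$ be fixed. Smooth compatible data with positive depth and positive Rayleigh--Taylor coefficient generate a unique smooth solution. It can be continued as long as $(\zeta,\bu)$ remains bounded in $H^N$ and the depth and $\mfa$ remain bounded from below.} See \cite{Lin,CoSh,CL} for existence, \cite{Mel} for topography, \cite{KTV} for the periodic setting, and \cite{WZZZ,IPTT} for continuation. These works deal with various geometries, and their proofs apply to a periodic layer with a smooth bottom.

The quantitative estimates in these works are not stated uniformly in the size of the domain, and our solutions have $H^N$ norms of order $1/\eps$. We therefore prove the estimate that we need. It relies on Alinhac's good unknown, as in \cite{CL,MR}. We write $\wt f=f-f_a$ for the difference of two functions on $\cS$, and
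$$
d(t)=|\wt\zeta(t)|_{H^N(\T^2_\eps)}+\Abs{\wt\bu(t)}_{H^N(\cS)}.
$$

\begin{proposition}\label{propstab}
Let $K>0$. There are $C_1,\nu_0>0$, depending on $K$, $N$, $b$ and $\Gamma$ but not on $\eps$, with the following property. Let $(\zeta_a,\bu_a,P_a)$ satisfy, on $[0,t_*]$, the points {\rm(1)} and {\rm(2)} of Proposition \ref{propapp}, with a number $\nu$ in place of $e^{-c_0/\eps}$. Assume that $\nu e^{C_1t_*}\leq\nu_0$. Then all smooth compatible data with $d(0)\leq\nu$ generate a smooth solution on $[0,t_*]$, and
$$
d(t)+\Abs{\wt P(t)}_{H^N(\cS)}\leq C_1\nu e^{C_1t}.
$$
\end{proposition}

\begin{proof}
We work on a time interval on which the solution exists and $\mathfrak d:=d+\nu$ is smaller than a constant independent of $\eps$. On $\cS$, the Eulerian derivatives are
$$
\partial_i^\Sigma=\partial_i-\frac{\partial_i\Sigma}{\partial_r\Sigma}\,\partial_r\quad(i=t,x_1,x_2),\qquad\partial_z^\Sigma=\frac1{\partial_r\Sigma}\,\partial_r,
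$$
with $\Sigma$ given by \eqref{straight}. We write $D^\Sigma=\dt^\Sigma+\bu\cdot\nabla^\Sigma$.

The constants in the Sobolev, trace and product inequalities on $\cS$ do not depend on $\eps$, as one sees with a partition of unity at unit scale. In particular, let $\Phi$ be smooth, let $f_a$ be bounded in $W^{N,\infty}$, and let $\wt f$ be small in $H^{N-1}$. Then, for $|\alpha|\leq N$,
\begin{equation}\label{moser}
\Abs{\Phi(f)-\Phi(f_a)}_{H^{N-1}}+\big\Vert\partial^\alpha\big(\Phi(f)-\Phi(f_a)\big)-d\Phi(f)\,\partial^\alpha\wt f\,\big\Vert_{L^2}\lesssim\Abs{\wt f}_{H^{N-1}} .
\end{equation}
The same estimate holds on $\T^2_\eps$.

\noindent{\bf Step 1.} The pressure and the time derivatives. The pressure solves
$$
\nabla_{x,r}\cdot(\mathsf P\,\nabla_{x,r}P)=-\partial_r\Sigma\ \mathrm{tr}\big((\nabla^\Sigma\bu)^2\big),
$$
where $\mathsf P$ is a positive definite matrix depending smoothly on $\nabla_{x,r}\Sigma$. It vanishes at $r=1$. At $r=0$, its conormal derivative is $\bN_b\cdot\nabla^\Sigma P=-1-\eps^2\bu_h\cdot(\nabla^2b)\bu_h$, where $\bu_h$ is the horizontal velocity. The function $P_a$ solves the corresponding problem up to errors $O(\nu)$.

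We subtract the two problems and keep $\mathsf P_a$ on the left-hand side. The elliptic estimates for this operator are uniform in $\eps$: the variational estimate follows from Poincar\'e's inequality in $r$, and the higher order estimates are local. We obtain
$$
\Abs{\wt P}_{H^N}\lesssim\Abs{(\mathsf P-\mathsf P_a)\nabla_{x,r}P}_{H^{N-1}}+\mathfrak d\lesssim \mathfrak d\,\big(1+\Abs{\wt P}_{H^N}\big),
$$
so that $\Abs{\wt P}_{H^N}\lesssim\mathfrak d$. The kinematic equation and then the momentum equation give $|\dt\wt\zeta|_{H^{N-1}}+\Abs{\dt\wt\bu}_{H^{N-1}}\lesssim\mathfrak d$. Differentiating the elliptic problem in time, we get in the same way $\Abs{\dt\wt P}_{H^{N-1}}\lesssim\mathfrak d$. In particular, $\mfa\geq1/(2K)$, and $\mfa$, $\dt\mfa$ and $\nabla_x\mfa$ are uniformly bounded.

\noindent{\bf Step 2.} Horizontal derivatives. Let $\partial^\alpha$ be a derivative in $x$ with $|\alpha|\leq N$, and define
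$$
\bu_\alpha=\partial^\alpha\wt\bu-(\partial^\alpha\wt\Sigma)\,\partial_z^\Sigma\bu,\qquad P_\alpha=\partial^\alpha\wt P-(\partial^\alpha\wt\Sigma)\,\partial_z^\Sigma P,\qquad\zeta_\alpha=\partial^\alpha\wt\zeta .
$$
The straightened Euler equations have the form $\Phi(f)=0$, where $f$ consists of $\bu$, $\dt\bu$, $\dt\Sigma$ and $\nabla_{x,r}(\Sigma,\bu,P)$. By Step 1, we have $\Abs{\wt f}_{H^{N-1}}\lesssim\mathfrak d$. By \eqref{moser}, $\partial^\alpha(\wt\Sigma,\wt\bu,\wt P)$ thus solves the equations linearized at $(\Sigma,\bu,P)$, up to $O(\mathfrak d)$ in $L^2$.

The linearization of $\partial_i^\Sigma g$ in the direction $(\dot\Sigma,\dot g)$ is $\partial_i^\Sigma(\dot g-\dot\Sigma\,\partial_z^\Sigma g)+\dot\Sigma\,\partial_z^\Sigma\partial_i^\Sigma g$. Therefore
$$
\Abs{D^\Sigma\bu_\alpha+\nabla^\Sigma P_\alpha}_{L^2}+\Abs{\nabla^\Sigma\cdot\bu_\alpha}_{L^2}+\Abs{P_\alpha}_{L^2}\lesssim\mathfrak d .
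$$
At $r=1$, we have $P_\alpha=\mfa\zeta_\alpha$, and \eqref{moser} applied to the kinematic equation gives
$$
|(\dt+\bu_h\cdot\nabla_x)\zeta_\alpha-\bu_\alpha\cdot\bN|_{L^2}\lesssim\mathfrak d .
$$
At $r=0$, we have $\wt\Sigma=0$ and $\wt\bu\cdot\bN_b=0$. Hence $\bu_\alpha\cdot\bN_b$ is a commutator, and the trace theorem gives
$$
|\bu_\alpha\cdot\bN_b|_{H^{1/2}}+|P_\alpha|_{H^{-1/2}}\lesssim\mathfrak d .
$$
We multiply the equation on $\bu_\alpha$ by $\partial_r\Sigma\,\bu_\alpha$ and integrate by parts. The transport term gives an exact time derivative, and the term at the bottom is $O(\mathfrak d^2)$. The term at the surface is $\int\mfa\zeta_\alpha(\dt+\bu_h\cdot\nabla_x)\zeta_\alpha+O(\mathfrak d^2)$. By Step 1, we conclude that
\begin{equation}\label{EE1}
\frac d{dt}\Big(\int_\cS\partial_r\Sigma\,|\bu_\alpha|^2+\int_{\T^2_\eps}\mfa\,\zeta_\alpha^2\Big)\lesssim\mathfrak d^2 .
\end{equation}

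\noindent{\bf Step 3.} The vorticity. The field $\boldsymbol\omega=\nabla^\Sigma\times\bu$ solves $D^\Sigma\boldsymbol\omega=\boldsymbol\omega\cdot\nabla^\Sigma\bu$, and $\boldsymbol\omega_a$ solves the corresponding equation up to $O(\nu)$ in $H^{N-1}$. We can write $D^\Sigma=\dt+\bu_h\cdot\nabla_x+\mathsf w\,\partial_r$, where
$$
\mathsf w=(\bu_3-\bu_h\cdot\nabla_x\Sigma-\dt\Sigma)/\partial_r\Sigma
$$
vanishes at $r=0$ and $r=1$. By \eqref{moser}, we have $\Abs{\wt{\mathsf w}}_{H^{N-1}}\lesssim\mathfrak d$ and $\Abs{D^\Sigma\wt{\boldsymbol\omega}}_{H^{N-1}}\lesssim\mathfrak d$. The usual estimate for transport equations gives
\begin{equation}\label{EE2}
\frac d{dt}\Abs{\wt{\boldsymbol\omega}}^2_{H^{N-1}}\lesssim\mathfrak d^2 .
\end{equation}

\noindent{\bf Step 4.} Conclusion. Let $E$ be the sum of $\nu^2$ and of the quantities differentiated in \eqref{EE1} and \eqref{EE2}, for all $|\alpha|\leq N$. Then $E\lesssim\mathfrak d^2$.

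Conversely, $E^{1/2}$ controls $|\wt\zeta|_{H^N}$ and the horizontal derivatives of $\wt\bu$ of order at most $N$. It therefore also controls $\nabla^{\Sigma_a}\times\wt\bu$ and $\nabla^{\Sigma_a}\cdot\wt\bu$ in $H^{N-1}$. Now $\partial_r\wt\bu$ is a linear combination of these two quantities and of $\nabla_x\wt\bu$, with coefficients depending smoothly on $\nabla_{x,r}\Sigma_a$. An induction on the number of derivatives in $r$ gives $\mathfrak d^2\lesssim E$.

Thus $\frac{d}{dt}E\lesssim E$, which gives the estimate of the proposition by Gronwall's lemma. If $\nu_0$ is small enough, the smallness of $\mathfrak d$ is propagated up to time $t_*$, and the solution exists up to this time by the continuation criterion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sectproof}

The solution in {\bf i} is the term $(M_0,W_0)$ of Proposition \ref{propformal}. It is unique because \eqref{mod} and the invertibility of $L$ determine its Taylor coefficients in $\tau$ recursively.

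Let $(\zeta_a,\bu_a,P_a)$ be given by Proposition \ref{propapp}. We approximate $(\zeta_a,\bu_a)_{\vert t=0}$ by smooth functions $(\zeta^0,\bu^\sharp)$, as closely as we wish in $C^{N+2}$. We set $\bu^0=\bu^\sharp-\nabla_{x,z}\chi$, where $\Delta_{x,z}\chi=\nabla_{x,z}\cdot\bu^\sharp$, with $\chi=0$ at the surface and $\bN_b\cdot\nabla_{x,z}\chi=\bN_b\cdot\bu^\sharp$ at the bottom. The data $(\zeta^0,\bu^0)$ are smooth and compatible. By the uniform elliptic estimates used in Step 1 above, they satisfy $d(0)\lesssim e^{-c_0/\eps}$.

Take $c=c_0$, $\nu=e^{-c_0/(2\eps)}$ and
$$
\tau_*=\min\Big(\tau_0,\frac{c_0}{4C_1}\Big).
$$
For small $\eps$, we have $d(0)\leq\nu$ for these data and for all those in {\bf iii}. Moreover $\nu e^{C_1\tau_*/\eps}\leq e^{-c_0/(4\eps)}\leq\nu_0$. By Proposition \ref{propstab}, the solution exists on $[0,\tau_*/\eps]$ and stays at a distance $O(e^{-c_0/(4\eps)})$ from $(\zeta_a,\bu_a,P_a)$ in $H^N$, and hence in $W^{N-2,\infty}$. Point (3) of Proposition \ref{propapp} gives \eqref{mainest}. \qed

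\section{Structure of the modulation equations and applications}\label{sect6}

\subsection{A Hamiltonian formulation}

The mean energy of a wave per unit horizontal area is
$$
\cE=\int_0^1h\,\ov{\big(\tfrac12|u|^2+Z\big)}\,ds .
$$
The next proposition shows that all the fluxes in \eqref{mod} derive from this function. It identifies \eqref{mod} with the equations given by Whitham's averaged variational principle.

\begin{proposition}\label{propham}
Along any differentiable family of waves over a fixed bottom, one has
$$
\dot\cE=\int_0^1\big(B\,\dot h+hU\cdot\dot m\big)\,ds+\Omega\,\dot A+\cF\cdot\dot k .
$$
In particular, the solutions of \eqref{mod} satisfy
$$
\dtau\cE+\nabla\cdot\Big(\int_0^1BhU\,ds+\Omega\cF\Big)=0 .
$$
\end{proposition}

\begin{proof}
Let $\mathsf L=\int_0^1h\,\ov{(\frac12|u|^2-Z)}\,ds$ be the averaged Lagrangian. With $\dot\bx=(\dot\xi,\dot Z)$, we have $\dot u=\dot U-\dot\sigma\bx'+\sD\dot\bx$, and therefore
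$$
\dot{\mathsf L}=\int_0^1\Big(\dot h\,\ov{\big(\tfrac12|u|^2-Z\big)}+h\,(U\cdot\dot U+\sa\,\dot\sigma)-h\,\ov{(\sD u+\be_z)\cdot\dot\bx}\Big)ds .
$$
In the last term, we use \eqref{eulerlag} and integrate by parts. The boundary terms vanish by \eqref{pc} and \eqref{pd}, and the variation of \eqref{pa} gives $\sum_jK_j\cdot\sd_j\dot\bx=\dot h-\sum_{j\leq2}\dot k_jK_j\cdot\bx'$. Using \eqref{drift} and $\ov{\frac12|u|^2-Z-p}=m\cdot U-B$, we find
$$
\dot{\mathsf L}=\int_0^1\big((m\cdot U-B)\,\dot h+hm\cdot\dot U\big)\,ds+A\,\dot\Omega-\cF\cdot\dot k .
$$
By \eqref{drift} again, $\ov{|u|^2}=m\cdot U+\Omega\sa$. Hence $\cE=\int_0^1hm\cdot U\,ds+\Omega A-\mathsf L$, and the formula for $\dot\cE$ follows. The conservation law is then obtained by inserting \eqref{mod}.
\end{proof}

\subsection{Whitham's system and the radiation stress}

From \eqref{mod} and \eqref{pe}, we deduce the following equations for $\varpi=\curl m$ and $m_s$:
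\begin{equation}\label{vort}
\dtau\varpi+\nabla\cdot(\varpi U)=0,\qquad\dtau m_s+\partial_s(\varpi U^\perp)+\nabla(U\cdot m_s)=0 .
\end{equation}

\begin{cor}
In Theorem \ref{main}, assume that $m^0$ is independent of $s$ and that $\curl m^0=0$. Then the same holds for $m$, and the solutions in {\bf ii} can be chosen irrotational. The modulation equations reduce to Whitham's system \cite{Wh67},
\begin{alignat*}{2}
&\dtau\sH+\nabla\cdot(\sH m+Ak)=0,&\qquad&\dtau m+\nabla\,\partial_\sH\cE=0,\\
&\dtau A+\nabla\cdot\partial_k\cE=0,&&\dtau k+\nabla\,\partial_A\cE=0,
\end{alignat*}
where $\cE$ is the energy of the Stokes wave with parameters $(\sH,m,k,A)$ over the bottom $b$.
\end{cor}

\begin{proof}
The system \eqref{vort} is linear and homogeneous in $(\varpi,m_s)$, so these analytic functions vanish identically. Then $B$ does not depend on $s$, and Proposition \ref{propham} shows that $\cE$ depends on $h$ only through $\sH$. The system follows from \eqref{mod} and \eqref{drift}.

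By \eqref{pb}, the form $\bu_a\cdot d\bx$ is equal at $t=0$ to the closed form $m^0\cdot dy+d\phi$, up to an exponentially small error. We can therefore take $\bu^\sharp$ irrotational in \S\ref{sectproof}. The solution then remains irrotational.
\end{proof}

In the general case, let $\langle\cdot\rangle$ be the mean in $\vartheta$, and define the mean discharge and the radiation stress by
\begin{align*}
Q&=\Big\langle\int_b^{\zeta_{\rm w}}\bu_{{\rm w},h}\,dz\Big\rangle,\\
\mathsf S&=\Big\langle\int_b^{\zeta_{\rm w}}\big(\bu_{{\rm w},h}\otimes\bu_{{\rm w},h}+P_{\rm w}\,\mathrm{Id}\big)\,dz\Big\rangle-\frac{Q\otimes Q}{\sH}-\frac{\sH^2}2\,\mathrm{Id}.
\end{align*}

\begin{cor}
As functions of $(\tau,X)$, the depth and the discharge of the solutions of Theorem \ref{main} converge weakly to $\sH$ and $Q$. These limits solve the Saint-Venant equations with radiation stress \cite{LHS},
$$
\dtau\sH+\nabla\cdot Q=0,\qquad\dtau Q+\nabla\cdot\Big(\frac{Q\otimes Q}{\sH}\Big)+\sH\,\nabla(\sH+b)=-\nabla\cdot\mathsf S .
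$$
\end{cor}

\begin{proof}
Let $P_b$ be the pressure at the bottom. Integrating \eqref{euler} over the depth and passing to the slow variables, we get the conservation of mass and
\begin{gather*}
\dtau\int\bu_h\,dz+\nabla\cdot\int(\bu_h\otimes\bu_h+P\,\mathrm{Id})\,dz=-P_b\nabla b,\\
\eps\dtau\int\bu_3\,dz+\eps\nabla\cdot\int\bu_3\bu_h\,dz=P_b-(\zeta-b).
\end{gather*}
Since $k\neq0$, a continuous function of $(\tau,X,\vartheta^\eps)$ converges weakly to its mean in $\vartheta$. By \eqref{mainest}, we can thus pass to the limit in these identities. The last one shows that $P_b$ converges weakly to $\sH$, and the others give the result.
\end{proof}

\subsection{Creation of horizontal vorticity}

To close the equations of the last corollary, it is customary to assume that the current does not depend on depth. We finally show that this assumption is not propagated when the current has vertical vorticity. The mechanism is the tilting of vortex lines by the wave drift, which is familiar for small waves from the work of Craik and Leibovich \cite{CrL}.

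\begin{cor}
In Theorem \ref{main}, assume that $m^0$ is independent of $s$ and that $\curl m^0\not\equiv0$. Then there are $c_1,\tau_1>0$ such that the solutions satisfy
$$
\Abs{\nabla_{x,z}\times\bu(0)}_{L^\infty}\leq C\eps,\qquad\Abs{(\nabla_{x,z}\times\bu)_h(\tau/\eps)}_{L^\infty}\geq c_1\tau-C\eps\quad(0\leq\tau\leq\tau_1).
$$
\end{cor}

\begin{proof}
We take the exterior derivative of \eqref{pb}. Since $\bu$ is exponentially close to $\bu_a$, we find that the vorticity at the point $\bx$ is
$$
h^{-1}\big(m_s^\perp+(k\cdot m_s^\perp)\,\bx'\big)+O(\eps).
$$
This gives the first estimate. The mean in $\theta$ of the leading term is the horizontal vector $m_s^\perp/h$. All the values of $\theta$ are attained within a distance $O(\eps)$ of any point $X$, so it suffices to show that $\dtau m_s\not\equiv0$ at $\tau=0$. By \eqref{vort} and \eqref{drift},
$$
\dtau m_s{}_{\vert\tau=0}=-(\curl m^0)\,\sa_s\,k^\perp .
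$$

It remains to see that $\sa$, or equivalently $\sigma$, is not constant in $s$ for a nonflat irrotational wave. This is classical \cite{Urs}. The function $1/(v_1-iv_2)$ is a periodic holomorphic function of the complex potential, and it is real at the bottom, where we take $\Psi=0$. The travel time $2\pi/\sigma$ is the integral of its squared modulus over a period, at fixed $\Psi$. By Parseval's formula, it is of the form $\sum_{n\geq0}q_n\cosh(nq\Psi)$, with $q>0$ and $q_n\geq0$. Since the flow is not uniform, $q_n>0$ for some $n\geq1$, and the travel time is strictly increasing in $\Psi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} D. G. Andrews, M. E. McIntyre, \emph{An exact theory of nonlinear waves on a Lagrangian-mean flow}, and \emph{On wave-action and its relatives}, J. Fluid Mech. 89 (1978).

\bibitem{BMV} M. Berti, A. Maspero, P. Ventura, \emph{Benjamin--Feir instability of Stokes waves in finite depth}, Arch. Ration. Mech. Anal. 247 (2023).

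\bibitem{BK} L. Boutet de Monvel, P. Kr\'ee, \emph{Pseudo-differential operators and Gevrey classes}, Ann. Inst. Fourier 17 (1967).

\bibitem{BG} F. P. Bretherton, C. J. R. Garrett, \emph{Wavetrains in inhomogeneous moving media}, Proc. Roy. Soc. London A 302 (1968).

\bibitem{BKS} T. J. Bridges, A. Kostianko, G. Schneider, \emph{A proof of validity for multiphase Whitham modulation theory}, Proc. Roy. Soc. A 476 (2020).

\bibitem{BKZ} T. J. Bridges, A. Kostianko, S. Zelik, \emph{Validity of the hyperbolic Whitham modulation equations in Sobolev spaces}, J. Differential Equations 274 (2021).

\bibitem{BM} T. J. Bridges, A. Mielke, \emph{A proof of the Benjamin--Feir instability}, Arch. Ration. Mech. Anal. 133 (1995).

\bibitem{BT} B. Buffoni, J. F. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.

\bibitem{CL} A. Castro, D. Lannes, \emph{Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity}, Indiana Univ. Math. J. 64 (2015).

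\bibitem{CL2} A. Castro, D. Lannes, \emph{Fully nonlinear long-wave models in the presence of vorticity}, J. Fluid Mech. 759 (2014).

\bibitem{Con} A. Constantin, \emph{Nonlinear Water Waves with Applications to Wave-Current Interactions and Tsunamis}, SIAM, 2011.

\bibitem{CS} A. Constantin, W. Strauss, \emph{Exact steady periodic water waves with vorticity}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{CoSh} D. Coutand, S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007).

\bibitem{CrL} A. D. D. Craik, S. Leibovich, \emph{A rational model for Langmuir circulations}, J. Fluid Mech. 73 (1976).

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).

\bibitem{CNS} R. P. Creedon, H. Q. Nguyen, W. A. Strauss, \emph{Proof of the transverse instability of Stokes waves}, Ann. PDE 11 (2025).

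\bibitem{DS} W.-P. D\"ull, G. Schneider, \emph{Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation}, J. Nonlinear Sci. 19 (2009).

\bibitem{DSW} W.-P. D\"ull, G. Schneider, C. E. Wayne, \emph{Justification of the nonlinear Schr\"odinger equation for the evolution of gravity driven 2D surface water waves in a canal of finite depth}, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{GP} D. Ginsberg, F. Pusateri, \emph{Long time regularity for 3d gravity waves with vorticity}, arXiv:2401.10096.

\bibitem{Hayes} W. D. Hayes, \emph{Conservation of action and modal wave action}, Proc. Roy. Soc. London A 320 (1970).

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{KTV} I. Kukavica, A. Tuffaha, V. Vicol, \emph{On the local existence and uniqueness for the 3D Euler equation with a free interface}, Appl. Math. Optim. 76 (2017).

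\bibitem{LL} P. D. Lax, C. D. Levermore, \emph{The small dispersion limit of the Korteweg--de Vries equation, I--III}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{Leb} G. Lebeau, \emph{Non linear optic and supercritical wave equation}, Bull. Soc. Roy. Sci. Li\`ege 70 (2001).

\bibitem{Lin} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005).

\bibitem{LHS} M. S. Longuet-Higgins, R. W. Stewart, \emph{Radiation stresses in water waves: a physical discussion, with applications}, Deep-Sea Res. 11 (1964).

\bibitem{Luke} J. C. Luke, \emph{A perturbation method for nonlinear dispersive wave problems}, Proc. Roy. Soc. London A 292 (1966).

\bibitem{MR} N. Masmoudi, F. Rousset, \emph{Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations}, Arch. Ration. Mech. Anal. 223 (2017).

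\bibitem{Mel} B. Melinand, \emph{Coriolis effect on water waves}, ESAIM Math. Model. Numer. Anal. 51 (2017).

\bibitem{OF} Y. Onuki, Y. Fujiwara, \emph{A reduced model for surface wave-current interactions without spatial scale separation}, arXiv:2606.03231.

\bibitem{SP} M. Stiassnie, D. H. Peregrine, \emph{On averaged equations for finite-amplitude water waves}, J. Fluid Mech. 94 (1979).

\bibitem{Totz} N. Totz, \emph{A justification of the modulation approximation to the 3D full water wave problem}, Comm. Math. Phys. 335 (2015).

\bibitem{TW} N. Totz, S. Wu, \emph{A rigorous justification of the modulation approximation to the 2D full water wave problem}, Comm. Math. Phys. 310 (2012).

\bibitem{Urs} F. Ursell, \emph{Mass transport in gravity waves}, Proc. Cambridge Philos. Soc. 49 (1953).

\bibitem{VY} J. Vanneste, W. R. Young, \emph{A consistent phase-averaged model of the interactions between surface gravity waves and currents}, arXiv:2602.21976.

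\bibitem{Wag} C. Wagschal, \emph{Le probl\`eme de Goursat non lin\'eaire}, J. Math. Pures Appl. 58 (1979).

\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao, Y. Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, Mem. Amer. Math. Soc. 270 (2021).

\bibitem{Wh65} G. B. Whitham, \emph{A general approach to linear and non-linear dispersive waves using a Lagrangian}, J. Fluid Mech. 22 (1965).

\bibitem{Wh67} G. B. Whitham, \emph{Non-linear dispersion of water waves}, J. Fluid Mech. 27 (1967).

\end{thebibliography}

\end{document}
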